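\documentclass{amsart}
\usepackage{amssymb}
\usepackage{algorithm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\be}{\bar\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fram}{{\sc fram}}

\begin{document}

\title[Acceleration with models of fixed relative accuracy]{Acceleration with first-order random models of fixed relative accuracy: sharp complexity for nonconvex optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{65K05, 90C30, 90C60, 90C15}
\keywords{Random models, relative gradient errors, acceleration, lower bounds.}

\begin{abstract}
Trust-region methods with first-order random models accept gradient errors that are a fixed fraction of the gradient norm, and find an $\epsilon$-stationary point in $O(\epsilon^{-2})$ iterations. For functions with Lipschitz gradient and Hessian, exact gradients allow $O(\epsilon^{-7/4})$. We determine what lies between. If the estimates make an angle at most $\theta<\pi/2$ with the gradient, the dimension-free complexity is
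$\epsilon^{-\frac32-\frac{\pi}{4(\pi-\theta)}}$
up to logarithmic factors. In particular, every fixed relative accuracy permits acceleration. The upper bound is attained by a restarted method with fractional memory, and holds even if the angle condition is met only with a fixed positive probability. The lower bound holds even with exact function values. We also obtain acceleration for all smooth convex functions under any fixed relative error below one, and the sharp exponent for convex quadratics.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
This paper is about the problem
\begin{equation}\label{eq:min}
\min_{x\in\R^n} f(x),
\end{equation}
where $f$ is smooth, possibly nonconvex, and known only through estimates that are accurate with a prescribed probability. Methods with random models were designed for this setting \cite{BSV,BCMS,CS,CMS}, and Morini and Rebegoldi \cite{MR} combined them with Inexact Restoration. For first-order models, the analyses in \cite{BCMS,CS,MR} give $O(\epsilon^{-2})$ expected iterations to reach $\|\nabla f(x)\|\le\epsilon$. These methods do not need a precise gradient where the gradient is large. What they use is, in essence, the condition
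\begin{equation}\label{eq:rel}
\|g-\nabla f(x)\|\le\alpha\|\nabla f(x)\|,\qquad \alpha=\sin\theta<1,
\end{equation}
which goes back to \cite{Carter,Polyak} and underlies the norm test for sample sizes \cite{BCNW}.

The natural question is how many iterations this economy costs. If only $\nabla f$ is Lipschitz continuous, it costs a constant factor at most, because $\epsilon^{-2}$ is optimal even with exact gradients \cite{CDHS1}. If the Hessian is also Lipschitz continuous, exact gradients give $O(\epsilon^{-7/4})$ \cite{Guilty,LL}, and for convex functions they give a quadratic speedup. These gains come from momentum, which amplifies errors. The accelerated guarantees under \eqref{eq:rel} that we know of concern convex functions, and require $\alpha$ to tend to zero as the condition number grows \cite{Gannot,Kornilov,Vasin}. For fixed $\alpha$ they do not improve the exponent of the gradient method.

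We show that acceleration is possible for every fixed $\alpha<1$, and we find the exponent. Put
\begin{equation}\label{eq:beta}
\beta=2-\frac{2\theta}{\pi}\in(1,2).
\end{equation}
Let $L$ and $M$ be the Lipschitz constants of the gradient and the Hessian, and let $\Delta$ bound the initial optimality gap. Up to logarithms and a factor depending on $\theta$, the number of estimates that is necessary and sufficient in high dimension is
\begin{equation}\label{eq:main}
\frac{\Delta\sqrt M}{\epsilon^{3/2}}\left(\frac{L}{\sqrt{M\epsilon}}\right)^{1/\beta};
\end{equation}
see Theorems \ref{thm:upper}, \ref{thm:random} and \ref{thm:lower}. The exponent of $1/\epsilon$ is $\frac32+\frac{\pi}{4(\pi-\theta)}$. It increases from $7/4$ to $2$ as $\theta$ goes from $0$ to $\pi/2$, and equals $9/5$ for $\alpha=1/2$. No Hessian information is used.

For smooth convex functions, the same idea replaces the count $L\Delta/\epsilon^2$ of the gradient method by $(L\Delta/\epsilon^2)^{2\pi/(3\pi-2\theta)}$, up to logarithms. For convex quadratics it gives $(L\Delta/\epsilon^2)^{1/\beta}$, which is optimal up to logarithms (Theorems \ref{thm:convex} and \ref{thm:lowerquad}). For general convex functions we do not close the gap between these two exponents.

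Several ingredients come from earlier work. Both of our bounds rest on an inequality of Kato for fractional powers of accretive operators \cite{Kato}. The number $\beta$ is familiar from polynomial iterations for linear operators with spectrum in a sector \cite{Nevanlinna}, and frequency-domain treatments of \eqref{eq:rel} appear in \cite{Gannot,LRP}. Restarting before the quadratic Taylor model loses its accuracy follows Li and Lin \cite{LL}. The convex analysis uses a discrete form of the memory functional of Dafermos \cite{Dafermos}. The hard function is a chain in the style of \cite{CDHS1} with quadratic chains inserted between its links, a device used for min-max problems in \cite{LTZJ}. For exact gradients, a lower bound of order $\epsilon^{-12/7}$ is proved in \cite{CDHS2}, and sharp bounds are the subject of the preprint \cite{Sharp}. We claim no novelty for that limiting case.

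Section \ref{sec:form} states the assumptions and shows where they hold. Section \ref{sec:alg} presents the algorithm, and Section \ref{sec:ana} bounds its complexity. Section \ref{sec:low} proves the lower bounds. Two auxiliary proofs are in the Appendix.

\section{Problem formulation}\label{sec:form}
Fix $\theta\in(0,\pi/2)$ and $\alpha=\sin\theta$. Unless stated otherwise, $C$ and $c$ denote positive constants that depend only on $\theta$.

\begin{assumption}\label{ass:L}
The gradient of $f$ is $L$-Lipschitz, and $f(x_0)-\inf f\le\Delta$ at the starting point $x_0$.
\end{assumption}

\begin{assumption}\label{ass:M}
The Hessian of $f$ exists and is $M$-Lipschitz in the operator norm.
\end{assumption}

\begin{assumption}\label{ass:random}
There are $\mathsf p_g>0$ and $\mathsf p_f>1/2$ such that the following estimates can be drawn at any point $x$. The probabilities are conditional on all earlier draws.
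\begin{itemize}
\item[(i)] A unit vector $d$ that satisfies $\ip{d}{\nabla f(x)}\ge\cos\theta\,\|\nabla f(x)\|$ with probability at least $\mathsf p_g$.
\item[(ii)] For any requested $\rho>0$, a number $\bar f$ that satisfies $|\bar f-f(x)|\le\rho$ with probability at least $\mathsf p_f$.
\end{itemize}
\end{assumption}

The estimates may be biased, and they are arbitrary when these inequalities fail. If $\nabla f(x)\neq0$, any $g$ satisfying \eqref{eq:rel} gives a direction $d=g/\|g\|$ as in (i). Here are three situations in which the angle condition arises.

First, consider an iteration of the method in \cite{MR} that is true and successful. In the notation of that paper, $\|g_k-\nabla f(x_k)\|\le\kappa\delta_k$ and $\|g_k\|\ge\eta_2\delta_k$, with $\kappa<\eta_1\eta_2/2$ and $\eta_1<1$. The angle is therefore below $\pi/6$. The analysis there does not ask for this angle to shrink with $\epsilon$.

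Second, compression and low-precision arithmetic produce relative errors. For even $n$, keeping the $n/2$ entries of the gradient that are largest in magnitude gives \eqref{eq:rel} with $\theta=\pi/4$.

Third, the projection of the gradient on a uniformly random subspace of dimension $n/2$ gives (i) with $\theta=\pi/4$ and $\mathsf p_g=1/2$, by symmetry.

The algorithm works with estimates of the following kind.

\begin{definition}\label{def:acc}
Let $\tau\ge0$. A vector $g$ is \emph{$\tau$-accurate} at $x$ if $\|g-\nabla f(x)\|\le\alpha\|\nabla f(x)\|+\tau$.
\end{definition}

Random models yield such vectors without any loss in $\alpha$. This matters because $\alpha$ enters the exponent.

\begin{lemma}\label{lem:boost}
Suppose Assumptions \ref{ass:L} and \ref{ass:random} hold, and let $\tau>0$ and $\varrho\in(0,1/2]$. At any $x$ one can compute a vector that is $\tau$-accurate with conditional probability at least $1-\varrho$. This takes $O(\log(1/\varrho))$ directions and $O(\log^2(1/\varrho))$ function estimates of accuracy $c\tau^2/L$. The hidden constants depend only on $\mathsf p_g$ and $\mathsf p_f$.
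\end{lemma}
\begin{proof}
See the Appendix.
\end{proof}

\section{A restarted method with fractional memory}\label{sec:alg}
We call the algorithm \fram{} (FRactional Averaging Method). It has a parameter $\gamma$ and an associated margin $\delta$:
\begin{equation}\label{eq:gamma}
0<\gamma<\gamma_*:=\frac12-\frac\theta\pi,\qquad \delta:=\cos(\pi\gamma)-\alpha>0 .
\end{equation}
Let $\Omega$ be the lower bidiagonal matrix acting on sequences $(y_k)_{k\ge0}$ by
\[
(\Omega y)_0=y_0,\qquad (\Omega y)_k=y_k+\tfrac k2\,(y_k-y_{k-1})\quad (k\ge1).
\]
Let $A=\Omega^{-\gamma}$ and $B=\Omega^{\gamma}$ be its principal powers. They are lower triangular, so their entries do not depend on the size at which $\Omega$ is truncated. For $t\ge0$ and $j\le k$, the entries of $(tI+\Omega)^{-1}$ are
\[
R_{kj}(t)=\frac1{t+1+j/2}\prod_{i=j+1}^k\frac{i/2}{t+1+i/2}.
\]
The standard integral formulas for fractional powers give
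\begin{equation}\label{eq:entries}
\begin{aligned}
A_{kj}&=\frac{\sin\pi\gamma}{\pi}\int_0^\infty t^{-\gamma}R_{kj}(t)\,dt &&(j\le k),\\
B_{kj}&=-\frac{\sin\pi\gamma}{\pi}\int_0^\infty t^{\gamma}R_{kj}(t)\,dt &&(j<k).
\end{aligned}
\end{equation}
The diagonal entries are $A_{kk}=a_k:=(1+k/2)^{-\gamma}$ and $B_{kk}=1/a_k$. The remaining parameters are
\begin{equation}\label{eq:par}
\be=\frac{(1-\alpha)\epsilon}{2},\quad
\tau=\frac{\delta\be}{24},\quad
\eta=\frac{\alpha\delta}{48L},\quad
r=\sqrt{\frac{\alpha\delta\be}{24M}},\quad
S=\frac{r\be}{\sqrt2\,\eta}.
\end{equation}

\begin{algorithm}[h!]
{\bf Algorithm \fram: FRactional Averaging Method}
\par\noindent\rule{\textwidth}{0.5pt}
\begin{flushleft}
{\bf Input:} $x_0\in\R^n$, $\gamma$ as in \eqref{eq:gamma}, and $\be,\eta,S$ as in \eqref{eq:par}.
\begin{itemize}[leftmargin=15pt]
\item[\bf 0.] {\bf Initialization.} Set $u_0=x_0$ and $k=0$.
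\item[\bf 1.] {\bf Trial point.} Compute
\[
v_k=\sum_{j<k}A_{kj}g_j,\qquad
z_k=\sum_{j<k}A_{kj}\frac{u_j+u_{j+1}}2+a_ku_k-\frac{\eta}{2a_k}v_k .
\]
\item[\bf 2.] {\bf Gradient estimate.} Obtain an estimate $g_k$ of $\nabla f(z_k)$. If $\|g_k\|\le\be$, return $z_k$ and stop.
\item[\bf 3.] {\bf Step.} Set $y_k=v_k+a_kg_k$ and
\[
w_k=\min\left\{\frac1{a_k^{2}},\ \frac{S-\sum_{j<k}w_j\|g_j\|^2}{\|g_k\|^2}\right\},\qquad
u_{k+1}=u_k-\eta w_ky_k .
\]
\item[\bf 4.] {\bf Restart test.} If $\sum_{j\le k}w_j\|g_j\|^2=S$, set $u_0=u_{k+1}$ and $k=0$. Otherwise increase $k$ by one. Go to Step 1.
\end{itemize}
\end{flushleft}
\end{algorithm}

An \emph{epoch} is the sequence of iterations between two restarts. It is \emph{completed} if it ends with a restart in Step 4. The rows of $A$ are probability vectors (Lemma \ref{lem:A}). Thus Step 3 moves along an average $y_k$ of past estimates, and Step 1 places the trial point near an average of past iterates. Only the last weight of an epoch can be smaller than $a_k^{-2}$. It is shortened so that the budget $S$ is met exactly.

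The following heuristic explains the choice of $\gamma$ and is not used in the proofs. For an oscillating signal, the summation in Step 3 causes a phase lag of $\pi/2$, and each of the two averages adds $\pi\gamma/2$. A relative error can add $\theta$. Stability requires a total below $\pi$, that is, $\gamma<\gamma_*$. Undamped classical momentum corresponds to $\gamma=1/2$ and leaves no room for errors.

Unlike the methods in \cite{CMS,MR}, \fram{} has no acceptance test. Function values are needed only in Lemma \ref{lem:boost}, and not at all if \eqref{eq:rel} always holds. Unlike the method in \cite{LL}, it does not return an average of the iterates in order to find a small gradient.

\section{Analysis of the algorithm}\label{sec:ana}
We first show that averaging preserves a positive correlation between the estimates and the gradients. We then prove that each completed epoch decreases $f$, and count the iterations. Convex objectives are treated last.

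\subsection{On the averaging matrix}
The next lemma is a finite-dimensional form of Kato's inequality \cite{Kato}. We include a proof to keep the paper self-contained.

\begin{lemma}\label{lem:kato}
Let $P$ be an operator on a finite-dimensional real inner product space, with $P+P^*$ positive definite. Let $0<\gamma<1/2$ and $Q=P^\gamma$. Then, for every $y$,
\[
\ip{Qy}{Q^*y}\ge\cos(\pi\gamma)\,\max\{\|Qy\|^2,\|Q^*y\|^2\}.
\]
In particular, for $y\ne0$ the angle between $Qy$ and $Q^*y$ is at most $\pi\gamma$, and the ratio of their norms lies between $\cos(\pi\gamma)$ and $1/\cos(\pi\gamma)$.
\end{lemma}
\begin{proof}
See the Appendix.
\end{proof}

Let $K\ge0$ and $s\in[0,1]$, and consider weights satisfying
\begin{equation}\label{eq:w}
w_k=(1+k/2)^s\quad(0\le k<K),\qquad 0<w_K\le(1+K/2)^s .
\end{equation}
For sequences $y=(y_0,\dots,y_K)$ of vectors in $\R^n$, put $\ip{y}{y'}_w=\sum_kw_k\ip{y_k}{y'_k}$. The matrices $\Omega$, $A$, $B$ act on the index $k$, and $B^*$ is the adjoint of $B$ for this inner product.

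\begin{lemma}\label{lem:A}
Suppose \eqref{eq:w} holds.
\begin{itemize}
\item[(i)] The rows of $A$ and $B$ sum to one, and $A$ has nonnegative entries. For fixed $j$, the numbers $-B_{kj}$, $k>j$, are nonnegative and nonincreasing in $k$.
\item[(ii)] $\ip{\Omega y}{y}_w\ge\frac12\|y\|_w^2$ and $\|Ay\|_w\le\sqrt2\,\|y\|_w$ for all $y$.
\item[(iii)] $\sum_{k<K}w_k\ge K^{1+s}/4$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The constant sequence is an eigenvector of $\Omega$ with eigenvalue one, hence also of $A$ and $B$. The other claims follow from \eqref{eq:entries}, since $R_{kj}(t)$ is nonnegative and nonincreasing in $k$.

(ii) Put $w_{K+1}=0$. The inequality $\ip{y_k-y_{k-1}}{y_k}\ge\frac12(\|y_k\|^2-\|y_{k-1}\|^2)$ gives
\[
\ip{\Omega y}{y}_w\ge\sum_{k=0}^K\Big(w_k-\tfrac14\big[(k+1)w_{k+1}-kw_k\big]\Big)\|y_k\|^2 .
\]
By \eqref{eq:w}, $w_{k+1}\le\frac{k+3}{k+2}w_k$. So the square bracket is at most $\frac{2k+3}{k+2}w_k\le2w_k$, which proves the first claim. It follows that $(tI+\Omega)^{-1}$ has norm at most $(t+\frac12)^{-1}$. By \eqref{eq:entries}, $A$ has norm at most $2^\gamma\le\sqrt2$.

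(iii) The sum is at least $\frac12\sum_{k=1}^Kk^s\ge K^{1+s}/(2+2s)$.
\end{proof}

\begin{lemma}\label{lem:pair}
Suppose \eqref{eq:gamma} and \eqref{eq:w} hold, and let the sequences $g$ and $p$ satisfy
\begin{equation}\label{eq:close}
\|g-p\|_w\le\alpha\|p\|_w+\tfrac\delta8\|g\|_w .
\end{equation}
Then $\ip{Bp}{Ag}_w\ge\frac{\alpha\delta}4\|g\|_w^2$.
\end{lemma}
\begin{proof}
Assume $g\neq0$. By \eqref{eq:close} and the triangle inequality, $\|g\|_w\le4\|p\|_w$. Hence
\[
\|g-p\|_w\le(\alpha+\delta/2)\|p\|_w,\qquad \alpha+\delta/2<\cos(\pi\gamma)<1 .
\]
Therefore $\|p\|_w\ge\frac12\|g\|_w$, and the angle $\phi$ between $p$ and $g$ is acute with $\sin\phi\le\alpha+\delta/2$. In particular $\phi<\frac\pi2-\pi\gamma$.

Let $y=Ag$ and $h=B^*y$, so that $g=By$. By Lemmas \ref{lem:kato} and \ref{lem:A}(ii), the angle between $g$ and $h$ is at most $\pi\gamma$, and $\|h\|_w\ge\alpha\|g\|_w$. The cosine of the angle between $p$ and $h$ is thus at least
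\[
\cos(\phi+\pi\gamma)=\sin\big(\tfrac\pi2-\pi\gamma-\phi\big)\ge\cos(\pi\gamma)-\sin\phi\ge\tfrac\delta2,
\]
by subadditivity of the sine on $[0,\pi/2]$. The claim follows because $\ip{Bp}{Ag}_w=\ip{p}{h}_w$.
\end{proof}

\subsection{Completed epochs}
The next lemma uses no convexity and no information on the sign of the curvature.

\begin{lemma}\label{lem:epoch}
Suppose Assumptions \ref{ass:L} and \ref{ass:M} hold. Consider a completed epoch with iterations $k=0,\dots,K$, in which each $g_k$ is $\tau$-accurate at $z_k$. Then
\[
f(u_0)-f(u_{K+1})\ge\tfrac16\,\alpha\delta r\be .
\]
\end{lemma}
\begin{proof}
The weights satisfy \eqref{eq:w} with $s=2\gamma$. We have $y=Ag$ and $\|g\|_w^2=S$. Since $\|g_k\|>\be$ for all $k$, the total weight $W=\sum_kw_k$ satisfies
\begin{equation}\label{eq:W}
\sqrt W\le\|g\|_w/\be .
\end{equation}
Define
\[
\bar u_k=\frac{u_k+u_{k+1}}2,\qquad \tilde z_k=\sum_{j\le k}A_{kj}\bar u_j .
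\]

\emph{The iterates stay close to $u_0$.} By the Cauchy--Schwarz inequality, Lemma \ref{lem:A}(ii) and \eqref{eq:W}, for $k\le K+1$,
\[
\|u_k-u_0\|\le\eta\sum_jw_j\|y_j\|\le\eta\sqrt W\,\|y\|_w\le\sqrt2\,\eta S/\be=r .
\]
By Lemma \ref{lem:A}(i), also $\|\tilde z_k-u_0\|\le r$.

\emph{The trial points are close to the averages $\tilde z_k$.} Step 1 and the relation $v_k=y_k-a_kg_k$ give
\[
\tilde z_k-z_k=-\frac\eta2a_kw_ky_k+\frac{\eta}{2a_k}v_k
=\frac\eta2\Big[(1-a_k^2w_k)\frac{y_k}{a_k}-g_k\Big].
\]
The factor $1-a_k^2w_k$ is zero for $k<K$ and lies in $[0,1]$ for $k=K$. The operator $B^*$ is upper triangular and has the same diagonal as $B$, so $y_K/a_K=(B^*y)_K$. Lemma \ref{lem:kato} gives $\|B^*y\|_w\le\|g\|_w/\alpha$. Hence
\begin{equation}\label{eq:shift}
\|\tilde z-z\|_w\le\frac\eta2\big(\|B^*y\|_w+\|g\|_w\big)\le\frac\eta\alpha\|g\|_w .
\end{equation}

\emph{The estimates are accurate for the Taylor model.} Let $q$ be the second-order Taylor polynomial of $f$ at $u_0$, and put $p_k=\nabla q(\tilde z_k)$. Then
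\[
\|\nabla f(z_k)-p_k\|\le L\|z_k-\tilde z_k\|+Mr^2/2 ,
\]
and Definition \ref{def:acc} yields
\[
\|g_k-p_k\|\le\alpha\|p_k\|+2L\|z_k-\tilde z_k\|+Mr^2+\tau .
\]
Take weighted norms and use \eqref{eq:W} and \eqref{eq:shift}:
\[
\|g-p\|_w\le\alpha\|p\|_w+\Big(\frac{2L\eta}{\alpha}+\frac{Mr^2}{\be}+\frac{\tau}{\be}\Big)\|g\|_w .
\]
By \eqref{eq:par}, each of the three fractions is at most $\delta/24$. Thus \eqref{eq:close} holds.

\emph{The model decreases.} The map $\nabla q$ is affine and the rows of $A$ sum to one. Hence $p_k=\sum_jA_{kj}\nabla q(\bar u_j)$, that is, $(Bp)_k=\nabla q(\bar u_k)$. The midpoint rule is exact for $q$, so
\[
q(u_k)-q(u_{k+1})=\ip{\nabla q(\bar u_k)}{u_k-u_{k+1}}=\eta w_k\ip{(Bp)_k}{y_k}.
\]
Summing over $k$ and applying Lemma \ref{lem:pair}, we obtain
\begin{equation}\label{eq:model}
q(u_0)-q(u_{K+1})=\eta\ip{Bp}{Ag}_w\ge\frac{\alpha\delta\eta}4\|g\|_w^2 .
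\end{equation}
The right-hand side equals $\alpha\delta r\be/(4\sqrt2)$. Finally, $f(u_0)=q(u_0)$ and
\[
|f(u_{K+1})-q(u_{K+1})|\le Mr^3/6=\alpha\delta r\be/144 .
\]
The claim follows from $\frac1{4\sqrt2}-\frac1{144}>\frac16$.
\end{proof}

\subsection{Iteration complexity}
Put
\[
\mathcal T=\frac{\Delta\sqrt M}{\epsilon^{3/2}},\qquad \kappa=\frac{L}{\sqrt{M\epsilon}} .
\]
For a number $\Gamma\ge1$, we say that $\gamma$ is \emph{tuned to $\Gamma$} if $\gamma=(1-1/\ell)\gamma_*$ with $\ell=\max\{2,\log\Gamma\}$. Since $\cos(\pi\gamma_*)=\alpha$ and $1+2\gamma_*=\beta$, we then have
\begin{equation}\label{eq:tuned}
\delta\ge c/\ell,\qquad \Gamma^{1/(1+2\gamma)}\le e\,\Gamma^{1/\beta},\qquad \Gamma^{1/(1+\gamma)}\le e\,\Gamma^{1/(1+\gamma_*)} .
\end{equation}

\begin{theorem}\label{thm:upper}
Suppose Assumptions \ref{ass:L} and \ref{ass:M} hold, with $\mathcal T\ge1$ and $\kappa\ge1$. Let $\gamma$ be tuned to $\kappa$, and let
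\begin{equation}\label{eq:N}
N=\big\lceil C\,\mathcal T\kappa^{1/\beta}\log^2(2\kappa)\big\rceil
\end{equation}
for a sufficiently large $C$ depending only on $\theta$. If the estimates it receives are $\tau$-accurate, \fram{} stops within $N$ iterations and returns a point $z$ with $\|\nabla f(z)\|\le\epsilon$.
\end{theorem}
\begin{proof}
If the method stops at $z_k$, then
\[
(1-\alpha)\|\nabla f(z_k)\|\le\|g_k\|+\tau\le2\be=(1-\alpha)\epsilon .
\]
By Lemma \ref{lem:epoch}, the number of completed epochs is at most
\[
\frac{6\Delta}{\alpha\delta r\be}\le C\delta^{-3/2}\,\mathcal T .
\]
If an epoch reaches the index $k$, then $\be^2\sum_{j<k}w_j\le S$. By Lemma \ref{lem:A}(iii),
\[
k^{1+2\gamma}\le4S/\be^2\le C\delta^{-1/2}\kappa .
\]
So every epoch has at most $C\delta^{-1/2}\kappa^{1/(1+2\gamma)}$ iterations. Multiply the two bounds, allowing for one uncompleted epoch, and use \eqref{eq:tuned}.
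\end{proof}

We now return to random models. Run \fram{} and compute each $g_k$ by Lemma \ref{lem:boost} with $\varrho=1/(2N)$. Whenever the run stops or has made $N$ iterations, start a new run from $x_0$.

\begin{definition}
The hitting time $\mathcal K_\epsilon$ is the number of directions and function estimates drawn before this procedure first produces a trial point $z$ with $\|\nabla f(z)\|\le\epsilon$.
\end{definition}

\begin{theorem}\label{thm:random}
Under the hypotheses of Theorem \ref{thm:upper} on $f$ and $\gamma$, and under Assumption \ref{ass:random},
\[
\mathbb E[\mathcal K_\epsilon]=O\big(N\log^2(2N)\big),
\]
where $N$ is given by \eqref{eq:N} and the hidden constant depends only on $\mathsf p_g$ and $\mathsf p_f$. Function estimates are requested with an accuracy $\rho\ge c\,\epsilon^2/(L\log^2(2\kappa))$.
\end{theorem}
\begin{proof}
Conditionally on the earlier runs, all estimates in a run are $\tau$-accurate with probability at least $1/2$. By Theorem \ref{thm:upper}, such a run produces the required point. The expected number of runs is therefore at most two. Lemma \ref{lem:boost} bounds the cost of each run and gives the accuracy.
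\end{proof}

\subsection{Convex objectives}
For convex functions we drop Assumption \ref{ass:M} and average only the estimates. With $\be$, $\tau$, $\eta$ as in \eqref{eq:par}, put $u_{-1}=x_0$ and iterate
\begin{equation}\label{eq:cvx}
z_k=u_{k-1}-\frac{\eta}{a_k}\sum_{j<k}A_{kj}g_j,\qquad u_k=z_k-\eta g_k,\qquad k=0,1,\dots
\end{equation}
Here $g_k$ is an estimate of $\nabla f(z_k)$, and the method returns $z_k$ as soon as $\|g_k\|\le\be$.

\begin{theorem}\label{thm:convex}
Let $f$ be convex and satisfy Assumption \ref{ass:L}. Let $\Gamma=L\Delta/\epsilon^2\ge1$, let $\gamma$ be tuned to $\Gamma$, and suppose all estimates are $\tau$-accurate.
\begin{itemize}
\item[(i)] Method \eqref{eq:cvx} returns a point with $\|\nabla f(z)\|\le\epsilon$ within
\[
C\,\Gamma^{2\pi/(3\pi-2\theta)}\log^2(2\Gamma)\quad\text{iterations.}
\]
\item[(ii)] If $f$ is quadratic, \fram{} with $S=\infty$ returns such a point within $C\,\Gamma^{1/\beta}\log^2(2\Gamma)$ iterations.
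\end{itemize}
\end{theorem}
\begin{proof}
The returned point is checked as in Theorem \ref{thm:upper}. Suppose that the method has not stopped at the iterations $0,\dots,K$.

(i) Use the weights $w_k=1/a_k$, which satisfy \eqref{eq:w} with $s=\gamma$. With $y=Ag$, the iteration reads $u_{k-1}-u_k=\eta w_ky_k$. Put $p_k=\nabla f(u_k)$. Since $\|u_k-z_k\|=\eta\|g_k\|$ and $\|g_k\|>\be$,
\[
\|g_k-p_k\|\le\alpha\|p_k\|+2L\eta\|g_k\|+\tau\le\alpha\|p_k\|+\tfrac\delta8\|g_k\| .
\]
Thus \eqref{eq:close} holds, and Lemma \ref{lem:pair} gives
\begin{equation}\label{eq:cvx1}
\frac{\alpha\delta\eta}4\|g\|_w^2\le\eta\ip{Bp}{y}_w=\sum_{k=0}^K\ip{(Bp)_k}{u_{k-1}-u_k}.
\end{equation}
Write $b_{kj}=-B_{kj}\ge0$ for $j<k$. Since the rows of $B$ sum to one,
\[
(Bp)_k=p_k+\sum_{j<k}b_{kj}(p_k-p_j).
\]
The function $D_j(u)=f(u)-f(u_j)-\ip{p_j}{u-u_j}$ is convex and nonnegative. It vanishes at $u_j$, and its gradient at $u_k$ is $p_k-p_j$. By convexity of $f$ and of each $D_j$, the right-hand side of \eqref{eq:cvx1} is at most
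\[
f(u_{-1})-f(u_K)+\sum_{j=0}^{K-1}\ \sum_{k=j+1}^Kb_{kj}\big(D_j(u_{k-1})-D_j(u_k)\big).
\]
Summation by parts shows that each inner sum equals
\[
\sum_{k=j+1}^{K-1}(b_{k+1,j}-b_{kj})D_j(u_k)-b_{Kj}D_j(u_K),
\]
which is nonpositive by Lemma \ref{lem:A}(i). Hence $\frac{\alpha\delta\eta}{4}\|g\|_w^2\le\Delta$. Lemma \ref{lem:A}(iii) now gives $K^{1+\gamma}\le C\delta^{-2}\Gamma$. Conclude by \eqref{eq:tuned}, noting that $1+\gamma_*=(3\pi-2\theta)/(2\pi)$.

(ii) Here $q=f$. The derivation of \eqref{eq:model} needs no bound on $\|u_k-u_0\|$, and the term $Mr^2$ is absent. So \eqref{eq:model} holds for every $K$, and $K^{1+2\gamma}\le C\delta^{-2}\Gamma$. Conclude again by \eqref{eq:tuned}.
\end{proof}

If $f$ is $\mu$-strongly convex and $\|\nabla f(x_0)\|\le2\epsilon$, we may take $\Delta=2\epsilon^2/\mu$, so that $\Gamma=2L/\mu$. Restarting \eqref{eq:cvx} therefore halves a bound on the gradient norm every
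\[
O\big((L/\mu)^{2\pi/(3\pi-2\theta)}\log^2(2L/\mu)\big)
\]
iterations. The exponent is smaller than one for every $\alpha<1$.

\section{Optimality of the exponent}\label{sec:low}
In this section a call at a point $z$ returns a function value together with a vector satisfying \eqref{eq:rel}. This is at least as informative as Assumption \ref{ass:random}(i) with $\mathsf p_g=1$. The errors may depend on the earlier calls. An algorithm is given $x_0=0$ and chooses points $z_0,z_1,\dots$, where $z_i$ depends on the answers at $z_0,\dots,z_{i-1}$. It is defined in every dimension and is otherwise unrestricted.

\begin{definition}\label{def:needs}
A class of functions \emph{needs more than $N$ calls} if both statements below hold.
\begin{itemize}
\item[(a)] For every deterministic algorithm there are a function $f$ in the class and admissible answers with exact function values, such that $\|\nabla f(z_i)\|>\epsilon$ for all $i\le N$.
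\item[(b)] Let $R,\rho>0$ be arbitrary. For every randomized algorithm whose points satisfy $\|z_i\|\le R$, there are $f$ in the class and admissible answers with function errors at most $\rho$, such that the same conclusion holds with probability at least $1/2$.
\end{itemize}
\end{definition}

\subsection{Chains}
We relax the notion of a zero-chain from \cite{CDHS1}. The gradient may now have components in all later coordinates, provided that a relative error can hide them.

\begin{lemma}\label{lem:chain}
Let $F:\R^d\to\R$ have an $L$-Lipschitz gradient, and let $\alpha'<\alpha$. Let $0\le d_0\le\dots\le d_N\le d$, and let $P_i$ be the orthogonal projector on the span $V_i$ of the first $d_i$ coordinates. Suppose that
\begin{align}
\|(I-P_{i+1})\nabla F(\omega)\|&\le\alpha'\|\nabla F(\omega)\| &&(\omega\in V_i,\ i<N),\label{eq:leak}\\
\|\nabla F(\omega)\|&\ge2\epsilon &&(\omega\in V_N).\label{eq:large}
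\end{align}
Then the class of functions $f(x)=F(U^Tx)$, where $U\in\R^{n\times d}$ has orthonormal columns and $n\ge d$ is arbitrary, needs more than $N$ calls.
\end{lemma}
\begin{proof}
Put $\omega_i=P_iU^Tz_i$, and answer the call at $z_i$, $i<N$, with
\begin{equation}\label{eq:answer}
F(\omega_i)\quad\text{and}\quad UP_{i+1}\nabla F(\omega_i).
\end{equation}
This answer involves only the first $d_{i+1}$ columns of $U$.

(a) Take $n=d+N+1$ and fix the first $d_0$ columns. Once $z_i$ is known, choose the columns $d_i+1,\dots,d_{i+1}$ orthogonal to $z_0,\dots,z_i$ and to the earlier columns. Once $z_N$ is known, choose the remaining columns in the same way. Then $U^Tz_i=\omega_i\in V_i$ for all $i\le N$. The answers are admissible by \eqref{eq:leak}, and the claim follows from \eqref{eq:large}.

(b) Draw $U$ uniformly at random. With the answers \eqref{eq:answer}, $z_i$ depends only on the random choices of the algorithm and on the first $d_i$ columns. Given these, each later column is uniform on the unit sphere of a subspace of dimension at least $n-d$. Hence
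\[
\mathbb E\|U^Tz_i-\omega_i\|^2\le dR^2/(n-d).
\]
For any $\varsigma>0$ and all large $n$, with probability at least $1/2$ we thus have $\|U^Tz_i-\omega_i\|\le\varsigma$ for all $i\le N$.

Choose $\varsigma$ so that $2L\varsigma\le(\alpha-\alpha')\epsilon$, and so that $F$ varies by at most $\rho$ between points of the ball of radius $R$ at distance at most $\varsigma$. On the event above, $\|\nabla f(z_i)\|\ge2\epsilon-L\varsigma>\epsilon$. The gradient error is at most $\alpha'\|\nabla f(z_i)\|+2L\varsigma\le\alpha\|\nabla f(z_i)\|$. So all answers are admissible.

Let the actual oracle return \eqref{eq:answer} when it is admissible, and exact values otherwise. The run is unchanged on this event. By averaging, some fixed $U$ has the required property.
\end{proof}

Let $0<\nu<1/2$ and let $m\ge2$ be even. Let $Z$ be the $m\times m$ lower shift, and define
\[
H=(I-Z)^{1-\nu},\qquad \sigma_j=\prod_{i=1}^{j-1}\Big(1+\frac{1-\nu}{i}\Big),\qquad \xi=H^{-T}\one .
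\]
Powers of $I-Z$ are lower triangular Toeplitz matrices, whose entries are the Taylor coefficients of the same powers of $1-z$.

\begin{lemma}\label{lem:H}
The following hold.
\begin{itemize}
\item[(i)] $\|H\|\le2$, $\|H^{-1}\|\le\sigma_m$, $\xi_j=\sigma_{m-j+1}$, and $e^{-1}j^{1-\nu}\le\sigma_j\le e\,j^{1-\nu}$.
\item[(ii)] Let $x\in\R^m$ be supported on the first $k$ coordinates, $0\le k<m$, and let $b\in\R$. Put $p=H(H^Tx-b\one)$. Then the part of $p$ beyond coordinate $k+1$ has norm at most $\sin(\pi\nu)\|p\|$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The absolute values of the coefficients of $(1-z)^{1-\nu}$ sum to $2$. The coefficients of $(1-z)^{\nu-1}$ are positive, and the first $j$ of them sum to $\sigma_j$. This gives the first three claims. The last one follows from $t-t^2/2\le\log(1+t)\le t$ for $t\ge0$.

(ii) Let $J=(I-Z)^{-1}$ and $G=J^\nu$, so that $H=G(I-Z)$. Then $p=Gv$ with
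\[
v=(I-Z)H^Tx-b\,e_1 .
\]
Since $H^T$ and $G^T$ are upper triangular, both $v$ and $G^Tv$ are supported on the first $k+1$ coordinates. The matrix $J+J^T=I+\one\one^T$ is positive definite. By Lemma \ref{lem:kato}, the angle between $p=Gv$ and $G^Tv$ is at most $\pi\nu$ unless $v=0$. The claim follows.
\end{proof}

\subsection{The lower bounds}

\begin{theorem}\label{thm:lower}
There are absolute constants $c_0,C_0>0$ with the following property. If $\mathcal T\ge C_0$ and $\kappa\ge C_0$, then the class of functions satisfying Assumptions \ref{ass:L} and \ref{ass:M} needs more than $\lfloor c_0\,\mathcal T\kappa^{1/\beta}\rfloor$ calls.
\end{theorem}
\begin{proof}
All constants in this proof are absolute. Let $\ell=\max\{2,\log\kappa\}$ and $\nu=(1-1/\ell)\theta/\pi$. Then
\begin{equation}\label{eq:nu}
\alpha':=\sin(\pi\nu)<\alpha,\qquad \kappa^{1/(2-2\nu)}\ge e^{-1}\kappa^{1/\beta}.
\end{equation}

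\emph{The function.} Put $\zeta=\xi/\|\xi\|$. Let $\zeta'$ be obtained from $\zeta$ by setting its first $m/2$ entries to zero, and let $\psi=\zeta'/\|\zeta'\|^2$. Then $\ip{\psi}{\zeta}=1$, and $\|\psi\|\le C$ by Lemma \ref{lem:H}(i).

Fix smooth functions $\Psi,\Phi:\R\to[0,\infty)$ that are nondecreasing and bounded, with bounded derivatives up to order three. We require $\Psi=0$ on $(-\infty,1/4]$, $\Psi=1$ on $[1/2,\infty)$, and $\Phi'\ge2$ on $[-1,1]$. Put $\chi(a)=2\int_a^\infty\Psi(-t)\,dt$. Then $\chi\ge0$ is nonincreasing, vanishes on $[0,\infty)$, and has derivative $-2$ on $(-\infty,-1]$.

The variables are $T$ blocks $(s_t,x_t)\in\R\times\R^m$, listed in the order $s_1,x_1,s_2,x_2,\dots$. Put $o_0=1$ and $o_t=\ip{\psi}{x_t}$. For a constant $\Lambda\ge1$ to be chosen, define
\begin{align*}
Q(s,x)&=\tfrac12\Lambda\sigma_m^2\,\|H^T(x-s\zeta)\|^2,\\
F&=\sum_{t=1}^T\Big[Q(s_t,x_t)+\chi(s_t)-\Psi(o_{t-1})\,\Phi(s_t)\Big].
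\end{align*}

\emph{Points with a small gradient.} We claim that $\|\nabla F\|\le1$ implies $o_t\ge1/2$ for all $t$. Read $\Phi(s_{T+1})$ as zero. Then
\[
\nabla_{x_t}F=\nabla_xQ(s_t,x_t)-\Psi'(o_t)\Phi(s_{t+1})\,\psi .
\]
Since $\sigma_m^2HH^T\succeq I$, we get
\[
\Lambda\|x_t-s_t\zeta\|\le\|\nabla_xQ(s_t,x_t)\|\le C .
\]
Fix $\Lambda$ so large that this gives $|o_t-s_t|\le1/2$.

Suppose that $o_{t-1}\ge1/2$ and $s_t\le1$. The direction $(1,\zeta)$ in block $t$ has norm $\sqrt2$ and leaves $Q$ unchanged. The derivative of $F$ along it is
\[
\chi'(s_t)-\Phi'(s_t)-\Psi'(o_t)\Phi(s_{t+1})\le-2,
\]
because all three terms are nonpositive and one of the first two is at most $-2$. This contradicts $\|\nabla F\|\le1$. Hence $s_t>1$ and $o_t\ge1/2$. The claim follows by induction from $o_0=1$.

\emph{The chain property.} For $1\le t\le T$ and $0\le k\le m/2$, let $V_{t,k}$ be spanned by the blocks before $t$, by $s_t$, and by the first $k$ coordinates of $x_t$. List these spaces in increasing order as $V_0,\dots,V_N$. Then $N=T(m/2+1)-1\ge Tm/2$.

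At a point of $V_{t,k}$ we have $o_j=0$ for all $j\ge t$. So the gradient vanishes in all blocks after $t$, and
\[
\nabla_{x_t}F=\Lambda\sigma_m^2\,H\big(H^Tx_t-b\one\big),\qquad b=s_t/\|\xi\| .
\]
For $k<m/2$, Lemma \ref{lem:H}(ii) gives \eqref{eq:leak}. For $k=m/2$ and $t<T$, the next space contains the whole of block $t$, so the left-hand side of \eqref{eq:leak} is zero. On $V_N$ we have $o_T=0$, hence $\|\nabla F\|>1$.

\emph{Scaling.} The terms of $F$ other than $Q$ depend on the disjoint pairs $(o_{t-1},s_t)$, and $Q$ is quadratic and nonnegative. By Lemma \ref{lem:H}(i), $\nabla F$ is $C_1m^{2-2\nu}$-Lipschitz, $\nabla^2F$ is $C_2$-Lipschitz, and $F(0)-\inf F\le C_3T$.

Replace $F$ by $2\epsilon\lambda F(\cdot/\lambda)$ with $\lambda=\sqrt{2C_2\epsilon/M}$. Then \eqref{eq:leak}, \eqref{eq:large} and Assumption \ref{ass:M} hold. Assumption \ref{ass:L} holds provided that
\[
2C_1\epsilon\,m^{2-2\nu}\le L\lambda,\qquad 2C_3\epsilon\lambda T\le\Delta .
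\]
For large $C_0$, these conditions allow an even $m\ge c\kappa^{1/(2-2\nu)}$ and an integer $T\ge c\mathcal T$. Both assumptions are preserved by $x\mapsto U^Tx$. Lemma \ref{lem:chain} and \eqref{eq:nu} complete the proof.
\end{proof}

Theorems \ref{thm:upper}, \ref{thm:random} and \ref{thm:lower} together establish \eqref{eq:main}. A single quadratic block shows that Theorem \ref{thm:convex}(ii) is also sharp up to logarithms.

\begin{theorem}\label{thm:lowerquad}
There are absolute constants $c_0,C_0>0$ such that, if $\Gamma=L\Delta/\epsilon^2\ge C_0$, the class of convex quadratics satisfying Assumption \ref{ass:L} needs more than $\lfloor c_0\Gamma^{1/\beta}\rfloor$ calls.
\end{theorem}
\begin{proof}
Choose $\nu$ as in \eqref{eq:nu}, with $\Gamma$ in place of $\kappa$. Let
\[
F(x)=\tfrac L8\,\|H^Tx-b\one\|^2,\qquad b^2=\frac{8\Delta}{Lm}.
\]
Then $\nabla F$ is $L$-Lipschitz and $F(0)-\inf F=\Delta$. By Lemma \ref{lem:H}(ii), \eqref{eq:leak} holds with $d_i=i$ and $N=m/2$. For $x\in V_N$, the last $m/2$ entries of $H^Tx-b\one$ equal $-b$. Hence
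\[
\|\nabla F(x)\|\ge\frac{L\,|b|\sqrt{m/2}}{4\sigma_m}=\frac{\sqrt{L\Delta}}{2\sigma_m}.
\]
This is at least $2\epsilon$ for some even $m\ge c\,\Gamma^{1/(2-2\nu)}$. Apply Lemma \ref{lem:chain}.
\end{proof}

\section{Conclusions and future work}
We determined, up to logarithmic factors, the complexity of finding a stationary point of a function with Lipschitz gradient and Hessian from gradient estimates of fixed relative accuracy. The accuracy used by trust-region methods with first-order random models already suffices to improve on $\epsilon^{-2}$. The best exponent depends on the angle $\theta$, and not on the probability with which that angle is achieved.

Several questions remain. For general convex functions, the optimal exponent of $L\Delta/\epsilon^2$ lies between $\pi/(2\pi-2\theta)$ and $2\pi/(3\pi-2\theta)$, and we do not know its value. We also do not know whether the logarithmic factors are needed. The method requires $L$, $M$ and $\theta$, and stores all the vectors of an epoch. A version that adapts to these constants and has short memory would be the natural next step. We have not tested the method numerically.

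\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:kato}]
Complexify the space. The spectrum of $P$ lies in the open right half-plane. Put
\[
\Xi(z)=(P-z)^{-1}+(P^*+z)^{-1}=(P^*+z)^{-1}(P+P^*)(P-z)^{-1}.
\]
For real $t$, the operator $\Xi(it)$ is positive definite, and $\Xi(z)=O(|z|^{-2})$ at infinity. The term $(P^*+z)^{-1}$ has no pole in the closed right half-plane. Closing the contour to the right, Cauchy's formula gives
\begin{equation}\label{eq:poisson}
P^s=\frac1{2\pi}\int_{-\infty}^{\infty}(it)^s\,\Xi(it)\,dt,\qquad 0\le s<1 .
\end{equation}
For a real vector $y$, let
\[
\mathcal E=\frac1{2\pi}\int_{-\infty}^{\infty}|t|^{2\gamma}\,\ip{\Xi(it)y}{y}\,dt .
\]
The real part of \eqref{eq:poisson} with $s=2\gamma$ gives
\[
\ip{Qy}{Q^*y}=\ip{P^{2\gamma}y}{y}=\cos(\pi\gamma)\,\mathcal E .
\]
Next use \eqref{eq:poisson} with $s=\gamma$ and with $s=0$. The Cauchy--Schwarz inequality for the positive forms $\Xi(it)$, and then for the integral, gives $|\ip{Qy}{v}|^2\le\mathcal E\|v\|^2$ for every $v$. Hence $\|Qy\|^2\le\mathcal E$. Taking adjoints in \eqref{eq:poisson} gives $\|Q^*y\|^2\le\mathcal E$ in the same way. This proves the inequality. The two consequences follow from $\ip{Qy}{Q^*y}\le\|Qy\|\,\|Q^*y\|$.
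\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:boost}]
Put $\tau'=\tau/(1+2\cot\theta)$, $h=\tau'/L$ and $\rho=\tau'^2/(4L)$. Draw $m_g=\lceil\log(2/\varrho)/\mathsf p_g\rceil$ directions $d_i$ at $x$. With probability at least $1-\varrho/2$, one of them satisfies the inequality in Assumption \ref{ass:random}(i).

At $x$ and at each point $x+hd_i$, let $\bar f$ be the median of $m_f$ function estimates of accuracy $\rho$, with $m_f$ odd. By the Azuma--Hoeffding inequality, a given median has error above $\rho$ with probability at most $\exp(-2m_f(\mathsf p_f-\frac12)^2)$. With $m_f=O(\log(1/\varrho))$, all $m_g+1$ medians are accurate with probability at least $1-\varrho/2$.

Suppose both events occur, and write $p=\nabla f(x)$. The difference quotients $s_i=(\bar f(x+hd_i)-\bar f(x))/h$ satisfy
\[
|s_i-\ip{p}{d_i}|\le Lh/2+2\rho/h=\tau' .
\]
Choose $i$ with the largest $s_i$, and return $g=s_id_i$. Then $t=\ip{p}{d_i}\ge\cos\theta\,\|p\|-2\tau'$. It follows that
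\[
t^2\ge\cos^2\theta\,\|p\|^2-4\tau'\cos\theta\,\|p\| ,
\]
by squaring if $\cos\theta\,\|p\|\ge2\tau'$, and because the right-hand side is nonpositive otherwise. Therefore
\[
\|p-td_i\|^2=\|p\|^2-t^2\le\big(\sin\theta\,\|p\|+2\tau'\cot\theta\big)^2 ,
\]
and $\|g-p\|\le\|p-td_i\|+\tau'\le\alpha\|p\|+\tau$.
\end{proof}

\end{document}
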